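\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{problem}{Problem}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\fr}{\mathrm{F}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SQ}{SQ}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{A query-optimal quantum-inspired algorithm\\ for semidefinite programming}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, the classical query complexity of semidefinite programming with sample and query access, the classical counterpart of the input model of low-rank quantum solvers.

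Given $m$ Hermitian constraint matrices of Frobenius norm at most $F$, our algorithm finds a density matrix whose worst constraint is within $\eps$ of the best possible. It makes $\Ot(mF^2/\eps^2+F^4/\eps^4)$ queries and runs in $\Ot(mF^2/\eps^2+(F/\eps)^{4.75})$ time, whatever the dimension. The best previous bound was $\Ot(mF^{14}/\eps^{28}+F^{22}/\eps^{46})$, times logarithms of the dimension [Chia, Gily\'en, Li, Lin, Tang, and Wang, STOC'20]. We show that both terms of our query bound are necessary, even for estimating the optimal value. The algorithm builds on the sparse stochastic gradient method that Gily\'en, Song, and Tang introduced for linear regression.
\end{abstract}

\section{Introduction}

How much faster can a quantum computer solve a semidefinite program (SDP)? When the constraint matrices have low rank and suitable quantum states can be prepared from them, there are quantum solvers whose running time is polylogarithmic in the matrix dimension $n$~\cite{bkl19,ag19}. The line of work begun by Tang~\cite{tang19} showed that classical algorithms with the analogous sampling access can match this dependence on $n$~\cite{cllw20,cglltw}. They do so at a steep price. For $m$ constraints of operator norm at most one and Frobenius norm at most $F$, the best known classical running time is~\cite[Corollary 6.25]{cglltw}
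\begin{equation}\label{eq:old}
\Ot\Big(m\frac{F^{14}}{\eps^{28}}\log^{13}n+\frac{F^{22}}{\eps^{46}}\log^{23}n\Big).
\end{equation}
Such exponents leave room for a very large polynomial quantum speedup. For regression and singular value transformation, the early exponents have since been cut sharply~\cite{gst22,bt24,ckr25}. To our knowledge \eqref{eq:old} has not been improved, and it is still the entry for this model in the recent comparison of SDP solvers in~\cite{bdgv26}.

We settle the query complexity of this problem: it is
\[
\widetilde\Theta\Big(m\frac{F^2}{\eps^2}+\frac{F^4}{\eps^4}\Big).
\]
Our algorithm is also fast. Its running time is $\Ot(mF^2/\eps^2+(F/\eps)^{2\omega})$, where $\omega$ is a matrix multiplication exponent. The exponent $46$ in \eqref{eq:old} thus drops to $4.75$, or to $6$ with schoolbook multiplication.

Our starting point is the regression algorithm of Gily\'en, Song, and Tang~\cite{gst22}. They replace the singular value decomposition of a sketch by a stochastic gradient iteration. Each step adds one sampled row of the input to a short description of the iterate, and the noise in the step is proportional to the iterate's norm. We use an iteration of this kind in place of the Gibbs states of earlier solvers. In each round we look at just one new column of one constraint matrix.

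\subsection{Our model}

\begin{definition}[Sample and query access, $\SQ(A)$]
For a Hermitian $A\in\C^{n\times n}$, the following operations are called \emph{queries} to $\SQ(A)$:
\begin{enumerate}
\item draw a column index $r$ with probability $\|Ae_r\|^2/\|A\|_\fr^2$;
\item given $r$, draw a row index $k$ with probability $|A_{kr}|^2/\|Ae_r\|^2$;
\item read an entry $A_{kr}$, a column norm $\|Ae_r\|$, or $\|A\|_\fr$.
\end{enumerate}
\end{definition}

This is the model of~\cite{cglltw,gst22}, with rows and columns exchanged, which makes no difference for Hermitian matrices. Queries, arithmetic operations, and draws of uniform random numbers take unit time.

\paragraph{Notations.}
We write $\|\cdot\|$ for the Euclidean and operator norms, $\dagger$ for the conjugate transpose, and $\ii=\sqrt{-1}$. A density matrix is a positive semidefinite matrix of trace one. The symbols $\Ot$ and $\widetilde\Theta$ hide factors polylogarithmic in $m$ and $F/\eps$. We fix any $\omega>2$ such that $d\times d$ matrices can be multiplied in $O(d^\omega)$ operations. One may take $\omega=2.372$~\cite{advxxz}.

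\subsection{Our results}

\begin{problem}[Semidefinite programming]
We are given $\SQ(A_1),\dots,\SQ(A_m)$ for Hermitian $n\times n$ matrices with $\|A_j\|_\fr\le F$, a vector $b\in\R^m$, and $\eps\in(0,F]$. Let
\[
f(X):=\min_{j}\big(\tr(A_jX)-b_j\big),\qquad \OPT:=\max_{X\succeq0,\ \tr X=1}f(X).
\]
Estimate $\OPT$ to within $\eps$, and describe a density matrix $X$ with $f(X)\ge\OPT-\eps$.
\end{problem}

After a change of sign and a constant rescaling of $\eps$, this includes the $\eps$-feasibility problem solved in~\cite{cllw20,cglltw}. We assume nothing about ranks or operator norms. Following~\cite{gst22}, we store vectors implicitly.

\begin{definition}[Sparse description]
A \emph{$T$-sparse description} of $x\in\C^n$ is an expression $x=\sum_{\tau\le T}c_\tau a_\tau$ with known coefficients $c_\tau$ and unit vectors $a_\tau$. For each $a_\tau$ we must be able, in constant time, to read an entry and to draw an index $k$ with probability $|(a_\tau)_k|^2$.
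\end{definition}

\begin{algorithm}[t]
\caption{Quantum-inspired SDP solving via stochastic gradient ascent}\label{alg}
\begin{algorithmic}[1]
\Statex \textbf{Input:} $\SQ(A_1),\dots,\SQ(A_m)$, $b$, and $\eps$, normalized as in Section~\ref{sec:main} (so $F=1$).
\State \textbf{Init:} Let $T=\Theta(\eps^{-2}\log(2m/\eps))$ be a large enough power of two. Set $\eta:=\sqrt{\ln(4T)/T}$, $\mu:=\sqrt{\ln(2m)/(6T)}$, and $w_j:=1$ for all $j$.
\For{$t=1,\dots,T$}
\State Draw a fresh \emph{seed} $\zeta_t=(s,\xi_1,\dots,\xi_T)$ with independent components. Here $s=\eta e^{\ii\theta}$, where $\theta$ has density $\frac2\pi\cos^2\theta$ on $[-\frac\pi2,\frac\pi2]$, and each $\xi_\sigma$ is uniform on the unit circle.
\State\label{line:solve} Compute $c_\sigma:=\xi_\sigma+s\sum_{\tau<\sigma}M_{\sigma\tau}c_\tau$ for $\sigma=1,\dots,t-1$. This implicitly defines
\[
x:=\sum_{\tau<t}c_\tau a_\tau,\qquad W_t:=\frac{xx^\dagger}{T+\sum_{\tau<t}|c_\tau|^2+\|x\|^2}.
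\]
\State Draw $j_t$ with probability proportional to $w_{j_t}$. Draw $(r_t,a_t,\beta_t)$ from $A_{j_t}$ as in Definition~\ref{def:grad}. Store $M_{t\tau}:=\beta_t(a_\tau)_{r_t}$ for all $\tau<t$.
\State Use Lemma~\ref{lem:estimate} to get estimates $\hat g_{tj}$ of $g_{tj}:=\tr(A_jW_t)-b_j$ for all $j$.
\State Multiply each $w_j$ by $\psi(-\mu\hat g_{tj})$, where $\psi(y):=1+y+y^2/2$.
\EndFor
\State \textbf{Output:} the descriptions of the $W_t$. Set $\overline W:=\frac1T\sum_tW_t$ and $X:=\overline W+(1-\tr\overline W)I/n$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Main result]\label{thm:main}
Let $T=\Theta\big(\frac{F^2}{\eps^2}\log\frac{2mF}{\eps}\big)$. With probability at least $0.9$, Algorithm~\ref{alg}, followed by one estimation step, solves the Problem using
\[
O(mT+T^2\log T)\text{ queries}\qquad\text{and}\qquad O(mT+T^\omega)\text{ time}.
\]
The solution $X$ is specified by $T$ vectors with $T$-sparse descriptions. In expected time $O(T\log T)$ we can simulate a measurement of $X$ in the computational basis. In the same time, given entry access to a Hermitian $H$, we can draw an unbiased estimate of $\tr(HX)$ with second moment $O(\|H\|_\fr^2)$.
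\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lower}
Let $m\ge1$ and let $\eps/F$ be below a small absolute constant. Any randomized algorithm that estimates $\OPT$ to within $\eps$ with probability $2/3$, in all dimensions, needs
\[
\Omega\Big(m\frac{F^2}{\eps^2}+\frac{F^4}{\eps^4\log^{10}(F/\eps)}\Big)
\]
queries in the worst case.
\end{theorem}

The query bound is therefore nearly optimal for every $m$, and the running time is nearly optimal once $m\ge(F/\eps)^{2.75}$.

\paragraph{Challenges.}
We view the SDP as a game between a player who picks constraints and a player who picks matrices. The game lasts $T$ rounds, so the matrix player can afford only about $T$ queries per round. Four obstacles stand in the way.
\begin{itemize}
\item A fresh two-sided sketch of the constraints seen so far would cost about $T^2$ queries. Reusing an old sketch is unsafe, because later constraints are chosen in response to it. We therefore evaluate a stored column only at indices that were sampled \emph{after} it. This is why $M$ is strictly lower triangular.
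\item That restriction lets us multiply the constraints only in their order of arrival, as in Oja's iteration~\cite{oja82}. With a fixed real step size, that iteration can have linear regret~\cite{garber23,linear26}. We use a complex step size and a harmonic measure argument.
\item Our matrices are indefinite, so an iterate can be far shorter than its coefficients suggest. Sampling from it would then be slow. We put the norm of the coefficients into the denominator of $W_t$ and show that this costs little.
\item Even without cancellation, the standard rejection sampler spends about $T^2$ time per sample. We reject in stages along a random binary tree, which brings this down to $T\log T$.
\end{itemize}

\subsection{Discussion}

\paragraph{Comparisons to prior work.}
The earlier quantum-inspired solvers~\cite{cllw20,cglltw} run matrix multiplicative weights and approximate each Gibbs state from a sketch. We never approximate a Gibbs state, nor do we estimate any constraint accurately within a round. The scheme of sampling one constraint per round and updating all weights from one shared sample is due to Clarkson, Hazan, and Woodruff~\cite{chw12}. Garber and Hazan~\cite{gh16} brought it to SDPs. Their running time already has the term $mF^2/\eps^2$, but its other terms are polynomial in $n$. Playing a freshly randomized low-rank matrix in each round is an idea from~\cite{al17,cdst19}.

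The quantum solver of van Apeldoorn and Gily\'en~\cite{ag19} for input given as quantum states scales as $\sqrt m/\eps^4+1/\eps^{7.5}$ when the trace norms are bounded. Its input model differs from ours. Still, our dependence on $\eps$ is now the milder one, while the quantum solver keeps its square root in $m$.

\paragraph{Comparison to \cite{gst22}.}
From that paper we take the length-squared stochastic gradient, the descriptions that grow by one term per step, and the weighted coefficient norm that measures cancellation. Its analysis rests on strong convexity, which we lack. Its authors do not study SDPs, and mention them only as a case where nesting subroutines inside an iteration becomes expensive. The move to complex step sizes is modeled on the interpolation proof of the multivariate Golden--Thompson inequality by Sutter, Berta, and Tomamichel~\cite{sbt17}. Their inequality does not apply to our non-Hermitian gradients, so we work directly with a classical estimate of Carleman.

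\paragraph{Comparisons to recent work.}
Brand\~ao, Dalzell, Gily\'en, and Vasconcelos~\cite{bdgv26} solve SDPs with $s$-sparse constraints of bounded operator norm in time $\Ot(ns/\eps^{4.5}+ms/\eps^2)$. They need no Frobenius bound but pay for the dimension, so the results are incomparable. Mande and Shao~\cite{ms25} proved quadratic lower bounds for other quantum-inspired problems. Quartic lower bounds have appeared for related linear algebra tasks~\cite{cgw25,chko26,mww26}. We claim no priority for the quartic term of Theorem~\ref{thm:lower}. We prove it because we need it for adaptive algorithms that estimate a single eigenvalue.

\paragraph{Outlook.}
For $m<(F/\eps)^{2\omega-2}$, a gap remains between our running time and the query complexity. It comes entirely from the triangular solves in line~\ref{line:solve}, and it would close if matrices could be multiplied in nearly quadratic time. We count arithmetic operations and have not analyzed bit complexity.

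\section{Proofs}

By rescaling, we take $F=1$ throughout. Section~\ref{sec:error} shows that the matrices $W_t$ do well against the sampled constraints. Section~\ref{sec:time} implements each round. Section~\ref{sec:main} adds the analysis of the weights $w_j$, and Section~\ref{sec:lower} proves the lower bound.

\begin{definition}\label{def:grad}
For a Hermitian $A\neq0$, draw $r$ with probability $\|Ae_r\|^2/\|A\|_\fr^2$ and set
\[
a:=\frac{Ae_r}{\|Ae_r\|},\qquad\beta:=\frac{\|A\|_\fr^2}{\|Ae_r\|},\qquad\hat A:=\beta\,ae_r^\dagger .
\]
For $A=0$, set $r:=1$, $a:=e_1$, and $\beta:=0$.
\end{definition}

Summing over the nonzero columns shows that, when $\|A\|_\fr\le1$, every fixed $x$ satisfies
\begin{equation}\label{eq:moments}
\E[\hat A]=A,\qquad\E\|\hat Ax\|^2=\E\big[\beta^2|x_r|^2\big]\le\|A\|_\fr^2\|x\|^2\le\|x\|^2 .
\end{equation}
Let $\hat A_t$ be the matrix drawn in round $t$. For any seed $\zeta=(s,\xi)$, define $x_0:=0$ and
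\begin{equation}\label{eq:iter}
x_t:=(I+s\hat A_t)x_{t-1}+\xi_ta_t=x_{t-1}+c_ta_t,\qquad c_t:=\xi_t+s\beta_t(x_{t-1})_{r_t}.
\end{equation}
These $c_t$ obey the recurrence in line~\ref{line:solve}. Put
\[
\Phi_t:=T+\sum_{\tau\le t}|c_\tau|^2+\|x_t\|^2,\qquad W_t(\zeta):=x_{t-1}x_{t-1}^\dagger/\Phi_{t-1}.
\]
The algorithm uses $W_t=W_t(\zeta_t)$.

\subsection{Error analysis of stochastic gradient ascent}\label{sec:error}

For a function $U$ on $\C$, let $U'(0)$ denote its derivative at $0$ along the real axis, and let
\[
\mathcal L[U]:=\frac{2}{\pi\eta}\int_{-\pi/2}^{\pi/2}U(\eta e^{\ii\theta})\cos\theta\,d\theta .
\]
Direct integration gives $\mathcal L[1]=\frac4{\pi\eta}$ and $\mathcal L[\re s^2]=\frac{4\eta}{3\pi}$. The next lemma is a form of Carleman's formula~\cite{levin96}. We prove it in Appendix~\ref{app:carleman}.

\begin{lemma}\label{lem:carleman}
Let $U$ be subharmonic on $\C$ and smooth near $0$, with $e^U$ continuous. If $U(0)=0$ and $U(\ii y)\le0$ for all real $y$, then $U'(0)\le\mathcal L[U]$.
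\end{lemma}

\begin{proposition}\label{prop:regret}
For every fixed $X\succeq0$ with $\tr X\le1$,
\[
\E\sum_{t=1}^T\tr(A_{j_t}W_t)\ \ge\ \E\sum_{t=1}^T\tr(A_{j_t}X)-4\sqrt{T\ln(4T)} .
\]
\end{proposition}

\begin{proof}
Let $\zeta=(s,\xi)$, with $s=\eta e^{\ii\theta}$, be one more seed, independent of the whole run. The seed $\zeta_t$ is independent of $j_t$ and of all earlier rounds. Hence replacing $W_t$ by $W_t(\zeta)$ does not change $\E\tr(A_{j_t}W_t)$. From now on $x_t$, $c_t$, and $\Phi_t$ refer to $\zeta$. Define
\[
\Gamma(\theta):=\E\Big[\sum_t\tr\big(A_{j_t}W_t(\zeta)\big)\Bigm|\theta\Big].
\]
The left side of the proposition is $\Gamma:=\frac2\pi\int\Gamma(\theta)\cos^2\theta\,d\theta$. We bound $\ln\Phi_T$ from above and from below.

\emph{Upper bound.} By \eqref{eq:iter}, $\Phi_t-\Phi_{t-1}=2\re(c_tx_{t-1}^\dagger a_t)+2|c_t|^2$. Condition on $\theta$, on $\xi_1,\dots,\xi_{t-1}$, on the earlier rounds, and on $j_t$. Then $r_t$ and $\xi_t$ are still fresh, so \eqref{eq:moments} gives
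\[
\E[c_ta_t]=sA_{j_t}x_{t-1},\qquad\E|c_t|^2\le1+\eta^2\|x_{t-1}\|^2 .
\]
Using $\ln(1+y)\le y$ and $\Phi_{t-1}\ge\max(T,\|x_{t-1}\|^2)$, we get
\[
\E[\ln\Phi_t-\ln\Phi_{t-1}]\le2\eta\cos\theta\,\tr\big(A_{j_t}W_t(\zeta)\big)+2\eta^2+2/T
\]
under this conditioning. Since $\Phi_0=T$, summing over $t$ yields
\begin{equation}\label{eq:upper}
\tfrac12\E[\ln\Phi_T\mid\theta]\le\eta\cos\theta\,\Gamma(\theta)+\tfrac12\ln T+1+\eta^2T .
\end{equation}

\emph{Lower bound.} Fix a unit vector $v$. For $z\in\C$ let
\[
P_\tau(z):=(I+z\hat A_T)\cdots(I+z\hat A_{\tau+1}),\qquad U(z):=\E\ln\|P_0(z)v\| ,
\]
with $P_T=I$. Write $y_\tau:=P_\tau(s)a_\tau$. Unrolling \eqref{eq:iter} and telescoping the product give
\[
x_T=\sum_\tau\xi_\tau y_\tau,\qquad P_0(s)v=v+s\sum_\tau\beta_\tau v_{r_\tau}y_\tau .
\]
Given the run and $\theta$, the $y_\tau$ are fixed and the $\xi_\tau$ are independent and uniform. Jensen's formula gives $\E_{\xi_\tau}\ln|\xi_\tau p+p'|\ge\ln|p|$ for scalars $p,p'$. Projecting $x_T$ onto $y_\tau$, we find $\E_\xi\ln\|x_T\|\ge\ln\|y_\tau\|$ for every $\tau$. Also $\Phi_T\ge\max(1,\|x_T\|^2)$. Therefore
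\[
\tfrac12\E_\xi\ln\Phi_T\ge\ln\max\big(1,\max_\tau\|y_\tau\|\big)\ge\ln\|P_0(s)v\|-\ln\Big(1+\eta\sum_\tau\beta_\tau|v_{r_\tau}|\Big).
\]
By \eqref{eq:moments}, $\E[\beta_\tau|v_{r_\tau}|]\le1$. Concavity of the logarithm now gives
\begin{equation}\label{eq:lower}
\tfrac12\E[\ln\Phi_T\mid\theta]\ge U(s)-\ln(1+\eta T).
\end{equation}

\emph{Combining the bounds.} The sequence $(j_t,r_t)_t$ takes finitely many values. So $U$ is a finite convex combination of logarithms of norms of vector polynomials, each equal to $v$ at $0$. It follows that $U$ is subharmonic, $e^U$ is continuous, $U$ is smooth near $0$, and
\[
U(0)=0,\qquad U'(0)=\E\sum_t\re v^\dagger\hat A_tv=\E\sum_tv^\dagger A_{j_t}v .
\]
For real $y$ and any $u$ determined before $r_t$ is drawn, \eqref{eq:moments} gives the conditional bound $\E\|(I+\ii y\hat A_t)u\|^2\le(1+y^2)\|u\|^2$. The cross term vanishes because $u^\dagger A_{j_t}u$ is real. Hence
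\[
U(\ii y)\le\tfrac12\ln\E\|P_0(\ii y)v\|^2\le Ty^2/2 .
\]
Lemma~\ref{lem:carleman} thus applies to $U(z)+\frac T2\re z^2$. Together with \eqref{eq:upper} and \eqref{eq:lower}, it gives
\[
\E\sum_tv^\dagger A_{j_t}v\le\mathcal L[U]+\frac{2\eta T}{3\pi}\le\Gamma+\frac4{\pi\eta}\Big(\tfrac12\ln T+1+\eta^2T+\ln(1+\eta T)\Big)+\frac{2\eta T}{3\pi}.
\]
We have $\eta\le1$ and $\eta^2T=\ln(4T)$, so the bracket is at most $\frac52\ln(4T)$. The right side is then at most $\Gamma+\frac{32}{3\pi}\sqrt{T\ln(4T)}$, which proves the claim for $X=vv^\dagger$.

For $X=0$, insert $\Phi_T\ge T$ into \eqref{eq:upper} and apply $\mathcal L$. This gives $\Gamma\ge-\frac4{\pi\eta}(1+\eta^2T)\ge-4\sqrt{T\ln(4T)}$. Every admissible $X$ is a convex combination of these two cases.
\end{proof}

\subsection{Time complexity analysis for sparse descriptions}\label{sec:time}

The following lemma refines the rejection sampler of~\cite{tang19}. Each trial succeeds about as often as before, but a failing trial is usually abandoned early.

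\begin{lemma}\label{lem:sample}
Let $x=\sum_{\tau\le T}c_\tau a_\tau$ be a sparse description, where $T\ge2$ is a power of two. Given $B>0$ with $B\ge\sum_\tau|c_\tau|^2$, put $\Phi:=B+\|x\|^2$. In expected time $O(T\log T)$ we can do each of the following:
\begin{enumerate}
\item[(a)] output index $k$ with probability $|x_k|^2/\Phi$, and the symbol $\bot$ with probability $B/\Phi$;
\item[(b)] output a number $\hat\Phi$ with $\E\hat\Phi=\Phi$ and $\E\hat\Phi^2\le2\Phi^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Place the $T$ terms $c_\tau a_\tau$ on the leaves of a complete binary tree in uniformly random order. For a node $J$, let $x^J$ be the sum of the terms below it.

A \emph{trial} begins as follows. With probability $|c_\tau|^2/(2B)$ it starts at the leaf of term $\tau$ and draws an index $k$ from $a_\tau$. With probability $1/(2T)$ it returns $\bot$. Otherwise it fails. A trial holding an index $k$ climbs toward the root. On reaching a node $J$ with children $J'$ and $J''$, it computes $x^{J'}_k$ and $x^{J''}_k$. It then passes $J$ with probability
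\[
\frac{|x^J_k|^2}{2|x^{J'}_k|^2+2|x^{J''}_k|^2}\le1,
\]
and fails otherwise. If it passes the root, it returns $k$.

By induction on the height $\ell$ of $J$, a trial passes $J$ while holding $k$ with probability $|x^J_k|^2/(2^{\ell+1}B)$. So it returns $k$ with probability $|x_k|^2/(2BT)$ and returns $\bot$ with probability $B/(2BT)$. Its success probability is $p=\Phi/(2BT)$, whatever the order of the leaves. The first successful trial gives (a).

For (b) we use inverse sampling~\cite{haldane45}. Let $G$ be the number of trials up to the third success, so $\Pr[G=g]=\binom{g-1}2p^3(1-p)^{g-3}$. Summing the series gives $\E\frac2{G-1}=p$ and $\E\frac2{(G-1)(G-2)}=p^2$. Hence $\hat\Phi:=4BT/(G-1)$ has the stated moments.

It remains to bound the cost. Let $S_\ell:=\sum_J\|x^J\|^2$, summed over the nodes of height $\ell$. A trial reaches height $\ell+1$ with probability $S_\ell/(2^{\ell+1}B)$ and spends $O(2^\ell)$ time there. Any two distinct terms lie below a common node of height $\ell$ with the same probability $\pi_\ell$. Expanding the squares,
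\[
\E S_\ell=(1-\pi_\ell)\sum_\tau|c_\tau|^2+\pi_\ell\|x\|^2\le\Phi .
\]
Choosing the leaf takes $O(\log T)$ time after $O(T)$ preprocessing. So a trial costs $O((\Phi/B)\log T)$ in expectation. Given the order, trials are independent with success probability $p$. By Wald's identity, each success costs $O((\Phi/B)\log T/p)=O(T\log T)$ in expectation.
\end{proof}

\begin{lemma}\label{lem:estimate}
In the setting of Lemma~\ref{lem:sample}, let $W:=xx^\dagger/\Phi$. In expected time $O(T\log T)$ we can draw indices $k,l$ and a scalar $\lambda$ such that, for every Hermitian $H$, the number $\hat h:=\re(\lambda H_{kl})$ satisfies
\[
\E\hat h=\tr(HW),\qquad\E\hat h^2\le2\|H\|_\fr^2 .
\]
In particular, all $m$ constraints can be estimated with $m$ further queries.
\end{lemma}

\begin{proof}
Draw $k$, $l$, and $\hat\Phi$ independently by Lemma~\ref{lem:sample}. If $k$ or $l$ is $\bot$, set $\lambda:=0$ and choose the indices arbitrarily. Otherwise compute $x_k$ and $x_l$ in $O(T)$ time and set $\lambda:=\hat\Phi/(x_k\overline{x_l})$. The pair $(k,l)$ has probability $|x_k|^2|x_l|^2/\Phi^2$. Thus $\E[\lambda H_{kl}]=\sum_{k,l}\overline{x_k}H_{kl}x_l/\Phi$ and $\E|\lambda H_{kl}|^2\le2\sum_{k,l}|H_{kl}|^2$.
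\end{proof}

For $W_t$ we apply these lemmas with $B=T+\sum_{\tau<t}|c_\tau|^2$, padding the description with zeros. Line~\ref{line:solve} makes no queries, but run naively it takes $O(T^3)$ time in total. We batch it on the dyadic schedule familiar from online convolution.

\begin{lemma}\label{lem:batch}
All executions of line~\ref{line:solve} can be carried out in total time $O(T^\omega)$.
\end{lemma}

\begin{proof}
Draw all seeds at the start, which does not change the distribution of the run. For $\sigma<k$, let $C_{\sigma k}$ be the coefficient $c_\sigma$ for the seed $\zeta_k$. At the end of round $t<T$, let $d$ be the largest power of two dividing $t$, and compute the block
\[
\sigma\in(t-d,t],\qquad k\in(t,t+d].
\]
The blocks meeting column $k$ are those whose $t$ is a nonzero truncation of the binary expansion of $k-1$. They cover the rows $1,\dots,k-1$ in increasing order. So the entries above a block are known when we reach it, and column $k$ is complete before round $k$.

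Within a block, the contribution of the rows $\tau\le t-d$ to the sums $\sum_\tau M_{\sigma\tau}C_{\tau k}$ is one product of shape at most $d\times T\times d$. It costs $O(Td^{\omega-1})$. We solve the remaining triangular recurrence by halving its rows: solve the upper half, add its contribution to the lower half, and solve the lower half. On $h$ rows the middle step costs $O(dh^{\omega-1})$. That each column has its own $s$ only rescales the columns. The recursion costs $O(d^\omega)$ in all. There are at most $T/d$ blocks of size $d$, so the total is $\sum_dO(T^2d^{\omega-2})=O(T^\omega)$.
\end{proof}

\subsection{Handling all the constraints: Proof of Theorem~\ref{thm:main}}\label{sec:main}

\paragraph{Normalization.}
We first arrange that $|\tr A_j|/n\le\eps/4$ for all $j$. If $n\ge16/\eps^2$, this holds already, since $|\tr A_j|\le\sqrt n$.

Otherwise $n=O(T)$. We read all the diagonals, subtract $(\tr A_j/n)I$ from $A_j$, and subtract $\tr A_j/n$ from $b_j$. This takes $O(mT)$ time, does not increase Frobenius norms, and does not change $f$ on density matrices. In round $t$ we compute the column norms of the shifted $A_{j_t}$, read the sampled column, and build a sampling table for it, all in $O(n)$ time.

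Next we subtract $\max_jb_j$ from every $b_j$, which shifts $f$ by a known constant. Let $\mathcal K:=\{W\succeq0:\tr W\le1\}$. Since $|\tr(A_jW)|\le1$ on $\mathcal K$, a constraint with $b_j<-2$ never attains the minimum there, and we discard it. Now $|b_j|\le2$.

Let $\OPT'$ be the maximum of $f$ on $\mathcal K$. Adding $(1-\tr W)I/n$ to $W\in\mathcal K$ changes $f$ by at most $\eps/4$. Hence $\OPT\le\OPT'\le\OPT+\eps/4$.

\paragraph{The weights.}
Let $p_t$ be the distribution of $j_t$, and write $\langle p_t,g_t\rangle:=\sum_jp_{tj}g_{tj}$. Condition on the earlier rounds and on $\zeta_t$. By Lemma~\ref{lem:estimate}, $\hat g_{tj}$ has mean $g_{tj}$ and second moment at most $(\sqrt2+2)^2\le12$. So, under this conditioning,
\begin{equation}\label{eq:psi}
\E\,\psi(\pm\mu\hat g_{tj})\le\exp(\pm\mu g_{tj}+6\mu^2)\quad\text{and}\quad\E\sum_jp_{tj}\psi(-\mu\hat g_{tj})\le\exp(-\mu\langle p_t,g_t\rangle+6\mu^2).
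\end{equation}
Let $Z$ be the final sum of the weights. The second bound and Jensen's inequality give
\[
\E\ln Z\le\ln m-\mu\,\E\sum_t\langle p_t,g_t\rangle+6\mu^2T .
\]
For the other direction we argue as in Catoni's mean estimator~\cite{catoni12}. Put $E_j:=\sum_t\big(\ln\psi(\mu\hat g_{tj})-\mu g_{tj}\big)$. The first bound in \eqref{eq:psi} gives $\E e^{E_j}\le e^{6\mu^2T}$, so $\E\max_jE_j\le\ln m+6\mu^2T$. Since $\psi(y)\psi(-y)=1+y^4/4\ge1$,
\[
\ln Z\ge\max_j\Big(-\sum_t\ln\psi(\mu\hat g_{tj})\Big)\ge-\mu\min_j\sum_tg_{tj}-\max_jE_j=-\mu Tf(\overline W)-\max_jE_j .
\]
Comparing the two estimates of $\ln Z$ and inserting the value of $\mu$,
\begin{equation}\label{eq:weights}
T\,\E f(\overline W)\ge\E\sum_t\langle p_t,g_t\rangle-\frac{2\ln m}\mu-12\mu T\ge\E\sum_t\langle p_t,g_t\rangle-10\sqrt{T\ln(2m)} .
\end{equation}

\paragraph{Correctness.}
Given the past, $j_t$ is independent of $W_t$, so $\E\langle p_t,g_t\rangle=\E[\tr(A_{j_t}W_t)-b_{j_t}]$. Let $X^*\in\mathcal K$ attain $\OPT'$. Then $\tr(A_jX^*)-b_j\ge\OPT'$ for every $j$. Proposition~\ref{prop:regret} and \eqref{eq:weights} now give
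\[
\E[\OPT'-f(\overline W)]\le4\sqrt{\frac{\ln(4T)}T}+10\sqrt{\frac{\ln(2m)}T}\le\frac\eps{400},
\]
if the constant in $T$ is large enough. The quantity $\OPT'-f(\overline W)$ is nonnegative. By Markov's inequality it is at most $\eps/4$ with probability $0.99$. In that case $|f(\overline W)-\OPT|\le\eps/4$ and $f(X)\ge\OPT-\eps/2$.

To estimate the value, apply Lemma~\ref{lem:estimate} to $W_t$ for a uniformly random $t$. This gives unbiased estimates of all the $\tr(A_j\overline W)$, with second moments at most $2$. The median of means of $O(\eps^{-2}\log2m)=O(T)$ such draws estimates all of them to within $\eps/4$ with probability $0.99$. This yields $f(\overline W)$ to within $\eps/4$, and so $\OPT$ to within $\eps/2$.

\paragraph{Cost and access to the output.}
Apart from line~\ref{line:solve}, each round and each of the final draws takes $O(m+T\log T)$ expected time, queries included. Lemma~\ref{lem:batch} adds $O(T^\omega)$ time and no queries. We abort if the time or the number of queries exceeds $100$ times its expected bound. The total failure probability stays below $0.1$.

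To measure $X$, pick $t$ uniformly, run Lemma~\ref{lem:sample}(a), and replace $\bot$ by a uniform index. To estimate $\tr(HX)$, take the estimate of $\tr(H\overline W)$ above. Then make one more draw from Lemma~\ref{lem:sample}(a), and if it is $\bot$, add $H_{kk}$ for a uniform $k$. The added term has mean $(1-\tr\overline W)\tr H/n$ and second moment at most $\|H\|_\fr^2$. \qed

\subsection{Lower bounds: Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

Here and in Appendix~\ref{app:quartic}, $n$ is a free size parameter and $b=0$. For $S\in\{\pm1\}^{N\times n}$, let
\[
\mathcal H(S):=\frac1{\sqrt{2Nn}}\begin{pmatrix}0&S\\S^\dagger&0\end{pmatrix}.
\]
This matrix has Frobenius norm one and largest eigenvalue $\|S\|/\sqrt{2Nn}$. Its norms and sampling distributions do not depend on $S$, so a query to $\SQ(\mathcal H(S))$ can be simulated by reading at most one entry of $S$. We also use that a uniformly random $S$ has $\|S\|\le\sqrt N+O(\sqrt n)$ with probability $1-o(1)$~\cite[Theorem 4.6.1]{vershynin18}. It suffices to prove the two terms of the bound separately.

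\emph{The first term.} Take $N=n$ large and $A_j=\mathcal H(S_j)$. Under the distribution $P_0$, all entries of all the $S_j$ are independent signs with mean $8\eps$. The distribution $P_j$ is the same, except that the entries of $S_j$ have mean zero.

Under $P_0$, the normalized all-ones vector shows that $\OPT\ge5\eps$ with probability $1-o(1)$ as $n\to\infty$. Under $P_j$, we have $\OPT\le\|A_j\|\le\eps$ with probability $1-o(1)$. A correct algorithm therefore distinguishes $P_0$ from every $P_j$ with constant advantage. If it makes $q$ queries, then for some $j$ it reads at most $q/m$ entries of $S_j$ in expectation under $P_0$. By the chain rule, the relative entropy of its transcript under $P_0$ with respect to $P_j$ is at most $(8\eps)^2q/m$. Pinsker's inequality gives $q=\Omega(m/\eps^2)$.

\emph{The second term.} Let all $m$ constraints equal $\mathcal H(S)$, so that $\OPT=\|S\|/\sqrt{2Nn}$. Set
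\[
L:=\ln n,\qquad N:=\lceil nL^5\rceil,\qquad\delta^2:=\frac1{nL^2},\qquad q:=\lfloor n^2/L^2\rfloor .
\]
In the \emph{null} case, $S$ is uniform. In the \emph{planted} case, $S$ is the entrywise sign of $Y:=G+\delta uv^\dagger$. Here $G\in\R^{N\times n}$ and $u\in\R^N$ are standard Gaussian, $v\in\{\pm1\}^n$ is uniform, and the three are independent. We prove the following in Appendix~\ref{app:quartic}.

\begin{lemma}\label{lem:quartic}
An adaptive algorithm that reads $q$ entries of $S$ distinguishes the two cases with advantage $o(1)$.
\end{lemma}

Let $\phi(y):=\E\operatorname{sign}(g+y)$ for a standard Gaussian $g$. Then $|\phi(y)-\sqrt{2/\pi}\,y|\le|y|^3$. In the planted case, given $u_i$, the signs $S_{ij}v_j$ are independent with mean $\phi(\delta u_i)$. Thus the variables $(Sv)_i^2/n$ are independent across $i$. They have mean
\[
1+(n-1)\E\,\phi(\delta u_i)^2=1+(2/\pi+o(1))L^{-2}
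\]
and second moment $O(1+n^2\delta^4)=O(1)$. By Chebyshev's inequality, with probability $1-o(1)$ we have $\|S\|^2\ge\|Sv\|^2/n\ge N(1+L^{-2}/2)$, and so $\|S\|\ge\sqrt N(1+L^{-2}/5)$.

In the null case, $\|S\|\le\sqrt N(1+O(L^{-5/2}))$ with probability $1-o(1)$. For large $n$, the values of $\OPT$ in the two cases therefore differ by more than $1/(10L^2\sqrt n)$. Take the largest $n$ with $\eps\le1/(20L^2\sqrt n)$. By Lemma~\ref{lem:quartic}, a correct algorithm needs more than $q=\Omega(\eps^{-4}/\log^{10}(1/\eps))$ queries. \qed

\begin{thebibliography}{99}\small
\bibitem{al17} Z. Allen-Zhu and Y. Li. Follow the compressed leader: faster online learning of eigenvectors and faster MMWU. ICML 2017.
\bibitem{advxxz} J. Alman, R. Duan, V. Vassilevska Williams, Y. Xu, Z. Xu, and R. Zhou. More asymmetry yields faster matrix multiplication. SODA 2025.
\bibitem{ag19} J. van Apeldoorn and A. Gily\'en. Improvements in quantum SDP-solving with applications. ICALP 2019.
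\bibitem{bt24} A. Bakshi and E. Tang. An improved classical singular value transformation for quantum machine learning. SODA 2024.
\bibitem{bb19} R. Bauerschmidt and T. Bodineau. A very simple proof of the LSI for high temperature spin systems. J. Funct. Anal. 276, 2019.
\bibitem{bdgv26} F. Brand\~ao, A. Dalzell, A. Gily\'en, and F. Vasconcelos. Solving sparse SDPs in sublinear time: a classical algorithm inspired by the quantum OR lemma. arXiv:2609.40302.
\bibitem{bkl19} F. Brand\~ao, A. Kalev, T. Li, C. Lin, K. Svore, and X. Wu. Quantum SDP solvers: large speed-ups, optimality, and applications to quantum learning. ICALP 2019.
\bibitem{cdst19} Y. Carmon, J. Duchi, A. Sidford, and K. Tian. A rank-1 sketch for matrix multiplicative weights. COLT 2019.
\bibitem{catoni12} O. Catoni. Challenging the empirical mean and empirical variance: a deviation study. Ann. Inst. H. Poincar\'e Probab. Statist. 48, 2012.
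\bibitem{chko26} S. Chakrabarti, D. Herman, J. L. Kim, and G. Ozgul. The quartic gap between quantum and dequantized algorithms for linear algebra is tight. arXiv:2610.42069.
\bibitem{ckr25} T. Chen, J. L. Kim, A. Ray, S. Chakrabarti, D. Herman, and N. Kumar. A simple analysis of a quantum-inspired algorithm for solving low-rank linear systems. arXiv:2508.13108.
\bibitem{cgw25} Y. Chen, A. Gily\'en, and R. de Wolf. A quantum speed-up for approximating the top eigenvectors of a matrix. SODA 2025.
\bibitem{cglltw} N.-H. Chia, A. Gily\'en, T. Li, H.-H. Lin, E. Tang, and C. Wang. Sampling-based sublinear low-rank matrix arithmetic framework for dequantizing quantum machine learning. STOC 2020; arXiv:1910.06151.
\bibitem{cllw20} N.-H. Chia, T. Li, H.-H. Lin, and C. Wang. Quantum-inspired sublinear algorithm for solving low-rank semidefinite programming. arXiv:1901.03254.
\bibitem{chw12} K. Clarkson, E. Hazan, and D. Woodruff. Sublinear optimization for machine learning. J. ACM 59, 2012.
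\bibitem{garber23} D. Garber. From Oja's algorithm to the multiplicative weights update method with applications. arXiv:2310.15559.
\bibitem{gh16} D. Garber and E. Hazan. Sublinear time algorithms for approximate semidefinite programming. Math. Program. 158, 2016.
\bibitem{gst22} A. Gily\'en, Z. Song, and E. Tang. An improved quantum-inspired algorithm for linear regression. Quantum 6, 2022.
\bibitem{haldane45} J. B. S. Haldane. On a method of estimating frequencies. Biometrika 33, 1945.
\bibitem{levin96} B. Ya. Levin. \emph{Lectures on Entire Functions}. AMS, 1996.
\bibitem{linear26} Linear regret for Oja's algorithm under oblivious rank-one rewards. arXiv:2612.14446.
\bibitem{ms25} N. Mande and C. Shao. Lower bounds for quantum-inspired classical algorithms via communication complexity. arXiv:2402.15686.
\bibitem{mww26} N. Menand, E. Waingarten, and D. Woodruff. Dimension-free $\ell_2^2$-sampling algorithms for eigenvalue estimation. arXiv:2612.02178.
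\bibitem{oja82} E. Oja. Simplified neuron model as a principal component analyzer. J. Math. Biol. 15, 1982.
\bibitem{sbt17} D. Sutter, M. Berta, and M. Tomamichel. Multivariate trace inequalities. Comm. Math. Phys. 352, 2017.
\bibitem{tang19} E. Tang. A quantum-inspired classical algorithm for recommendation systems. STOC 2019.
\bibitem{tropp11} J. Tropp. Freedman's inequality for matrix martingales. Electron. Commun. Probab. 16, 2011.
\bibitem{vershynin18} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
\end{thebibliography}

\appendix
\section{The half-disk estimate}\label{app:carleman}

\begin{proof}[Proof of Lemma~\ref{lem:carleman}]
For $K>0$, the function $U_K:=\max(U,-K)$ is continuous. Restrict it to the right half of the circle $|z|=\eta$, and extend it to the left half so that it is odd under $z\mapsto-\bar z$. Let $h$ be the Poisson integral of this boundary function. Then $h$ is bounded and harmonic in the disk, vanishes on the imaginary axis, and tends to $U_K$ on the open right arc.

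On the right half-disk, $U-h$ is subharmonic and bounded above. Its upper limit is at most zero at every boundary point except possibly $\pm\ii\eta$. The maximum principle for functions bounded above allows finitely many exceptional points, so $U\le h$ on the half-disk. Since $U(0)=h(0)=0$, we get $U'(0)\le h'(0)$. Differentiating the Poisson kernel and using oddness gives $h'(0)=\mathcal L[U_K]$. Let $K\to\infty$ and apply monotone convergence.
\end{proof}

\section{The planted instance}\label{app:quartic}

\begin{proof}[Proof of Lemma~\ref{lem:quartic}]
We may assume that the algorithm is deterministic and reads exactly $q$ distinct entries $(i_t,j_t)$. All expectations are taken in the planted case. Let $\mathcal G_t$ be generated by the values of $Y$ at the first $t$ queried positions, and let $\Pi_t:=\E[uv^\dagger\mid\mathcal G_t]$.

\paragraph{Part 1: reduction to the posterior mean.}
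In the null case the answers are independent uniform signs. A sign of mean $y$ has relative entropy at most $y^2$ with respect to a uniform sign. By the chain rule and Jensen's inequality, the relative entropy $D$ of the planted transcript with respect to the null one satisfies
\[
D\le\sum_t\E\Big[\E[\phi(\delta u_{i_t}v_{j_t})\mid\mathcal G_{t-1}]^2\Big]\le2\delta^2\,\E\sum_t(\Pi_{t-1})_{i_tj_t}^2+30\delta^6Nn .
\]
The last term uses $\E\sum_tu_{i_t}^6\le15Nn$, and it is $o(1)$. Each entry of $\Pi_t$ is a martingale. The step just before that entry is queried, capped at $q$, is a stopping time. Optional stopping, applied to each entry, gives
\begin{equation}\label{eq:kl}
D\le2\delta^2\,\E\|\Pi_q\|_\fr^2+o(1).
\end{equation}

\paragraph{Part 2: the posterior.}
Let $d_i$ be the number of queries in row $i$. Let $y_i\in\R^n$ hold the queried entries of row $i$ of $Y$, with zeros elsewhere. Put $\gamma(d):=\delta^2/(1+\delta^2d)$, and let $K^\circ$ denote a matrix $K$ with its diagonal set to zero. Integrating out $u$ shows that, given $\mathcal G_q$, the law of $v$ is proportional to $\exp(\frac12v^\dagger Jv)$, where
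\[
J:=\sum_i\gamma(d_i)(y_iy_i^\dagger)^\circ .
\]
It also shows that $\E[u_i\mid v,\mathcal G_q]=\gamma(d_i)y_i^\dagger v/\delta$. With $\Sigma:=\E[vv^\dagger\mid\mathcal G_q]$, we obtain
\begin{equation}\label{eq:post}
\|\Pi_q\|_\fr^2\le\delta^2\|\Sigma\|^2\sum_i\|y_i\|^2 .
\end{equation}

We claim that $\|J\|<1/4$ implies $\|\Sigma\|\le2$, by an argument from~\cite{bb19}. Put $K:=J+I/4$, so that $0\prec K\prec I/2$. Given $v$, draw $h\sim N(Kv,K)$. The joint density of $(v,h)$ is proportional to $\exp(h^\dagger v-\frac12h^\dagger K^{-1}h)$. Given $h$, the $v_j$ are thus independent with means $\tanh h_j$. The negative log-density of $h$ has Hessian at least $K^{-1}-I\succeq I$, so the Brascamp--Lieb inequality gives $\operatorname{Cov}(\tanh h)\preceq I$. Since $v$ has mean zero by symmetry, the law of total covariance gives $\Sigma\preceq2I$.

\paragraph{Part 3: bounding $J$.}
Outside an event of probability $O(n^{-10})$, all entries of $u$, $G$, and $Y$ are $O(\sqrt L)$, and $\|u\|^2\le2N$. In that case $\sum_i\|y_i\|^2=O(qL)$. Given $u$, $v$, and the past, $g_t:=G_{i_tj_t}$ is standard Gaussian. Let $z_t\in\R^n$ hold the entries of row $i_t$ of $Y$ queried before step $t$, with zeros elsewhere. We first show that
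\begin{equation}\label{eq:V}
V:=\Big\|\sum_tz_tz_t^\dagger\Big\|=O(n^2).
\end{equation}
For $1\le k<n$, let $Y^{(k)}$ and $G^{(k)}$ keep only the first $k$ queried entries of each row. Let $R_k$ be the set of rows queried more than $k$ times, so $|R_k|\le q/k$. Grouping the steps by the number of earlier queries in their row gives $V\le\sum_k\|Y^{(k)}_{R_k}\|^2$, where the subscript restricts the rows.

For fixed unit vectors $a$ and $a'$, we have $a^\dagger G^{(k)}a'=\sum_t\alpha_tg_t$, where the $\alpha_t$ are predictable and $\sum_t\alpha_t^2\le1$. This sum is therefore $1$-subgaussian. Take a union bound over $k$, over all row sets $R$ of size at most $q/k$, and over $\frac14$-nets for $a$ supported on $R$ and for $a'$. With probability $1-e^{-n}$, all these $k$ and $R$ satisfy
\[
\|G^{(k)}_R\|^2=O(n+Lq/k).
\]
Moreover $\|Y^{(k)}-G^{(k)}\|_\fr^2=O(\delta^2qL)=O(n)$. Summing over $k$ gives $V=O(n^2+L^2q)$, which is \eqref{eq:V}.

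Let $E_t:=e_{j_t}z_t^\dagger+z_te_{j_t}^\dagger$. If row $i_t$ was queried $d$ times before step $t$, write $\gamma_t:=\gamma(d)$ and $\gamma_t':=\gamma(d+1)$. Both are at most $\delta^2$, and $\gamma_t'-\gamma_t=-\gamma_t\gamma_t'$. Adding up the changes caused by the individual queries,
\[
J=\sum_t\gamma_t'g_tE_t+\sum_t\gamma_t'\delta u_{i_t}v_{j_t}E_t-\sum_t\gamma_t\gamma_t'(z_tz_t^\dagger)^\circ .
\]
The third sum has norm at most $2\delta^4V=O(L^{-4})$. A given column meets each row at most once, so Cauchy--Schwarz bounds the norm of the second sum by $2\delta^3\|u\|\sqrt V=O(L^{-1/2})$.

For the first sum, $z_t$ vanishes at coordinate $j_t$, so $E_t^2=\|z_t\|^2e_{j_t}e_{j_t}^\dagger+z_tz_t^\dagger$. Therefore
\[
\Big\|\sum_t(\gamma_t'E_t)^2\Big\|\le\delta^4\Big(\sum_i\|y_i\|^2+V\Big)=O(L^{-4}).
\]
We use the master tail bound of~\cite{tropp11}, together with the identity $\E e^{gB}=e^{B^2/2}$. For predictable symmetric $n\times n$ matrices $B_t$, it gives
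\[
\Pr\Big[\Big\|\sum_tg_tB_t\Big\|\ge\lambda\ \text{ and }\ \Big\|\sum_tB_t^2\Big\|\le\sigma^2\Big]\le2ne^{-\lambda^2/(2\sigma^2)} .
\]
Take $\lambda=1/8$ and $\sigma^2=O(L^{-4})$. For large $n$ we conclude that $\|J\|<1/4$ and $\sum_i\|y_i\|^2=O(qL)$, except with probability $O(n^{-10})$.

\paragraph{Part 4: conclusion.}
When both bounds hold, Part 2 and \eqref{eq:post} give $\|\Pi_q\|_\fr^2=O(\delta^2qL)$. The event that one of them fails is $\mathcal G_q$-measurable, and always $\|\Pi_q\|_\fr^2\le n\,\E[\|u\|^2\mid\mathcal G_q]$. By Cauchy--Schwarz, that event contributes $O(nN\cdot n^{-5})=o(1)$ to $\E\|\Pi_q\|_\fr^2$. Hence \eqref{eq:kl} gives $D=O(\delta^4qL)+o(1)=o(1)$, and Pinsker's inequality finishes the proof.
\end{proof}

\end{document}
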